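\documentclass[oneside]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\Sn}{{\mathbb{S}^n}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Be}{\mathrm{B}}

\begin{document}

\title[The weighted Yamabe problem]{The weighted Yamabe problem for every dimensional parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weighted Yamabe problem of Case asks for a minimizer of the normalized total weighted scalar curvature in the conformal class of a closed smooth metric measure space $(M^n,g,v^m dv_g)$, $n\ge 3$. It joins the Yamabe problem ($m=0$) to Perelman's $\nu$-entropy ($m=\infty$). Case solved it for integer $m$ and gave a counterexample for $m=\frac12$. We prove that it is solvable on every closed space if and only if $m=0$ or $m\ge 1$. The main step is a sharp comparison of the weighted Yamabe constants $\Lambda_m$ with each other and with the ordinary Yamabe constant $\Lambda_0$:
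\[
\frac{\Lambda_m(M)}{\Lambda_m(\Rn)}\le \frac{\Lambda_l(M)}{\Lambda_l(\Rn)}
\qquad\text{if } 0\le l<m,\quad m\ge 1,\quad \Lambda_m(M)>0 .
\]
For $m\ge1$ it reduces existence to the theorem of Aubin and Schoen. For $0<m<1$ it shows that the round sphere has the Euclidean constant and no minimizer. A variant of the argument at $m=\infty$ gives the Sobolev inequality with the Euclidean constant on minimal submanifolds of any codimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $n\ge3$, unless stated otherwise. By the solution of the Yamabe problem, the infimum
\[
Y(M,[g_0])=\inf_{g\in[g_0]}\frac{\int_M R_g\,dv_g}{\Vol(g)^{\frac{n-2}{n}}}
\]
is achieved in every conformal class. The decisive fact, due to Aubin \cite{Aubin} and Schoen \cite{Schoen}, is that $Y(M,[g_0])<Y(\Sn)$ unless the class is that of the round sphere. We refer to \cite{LP} for an account.

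Case \cite{Case} placed this problem in a one-parameter family. Let $m\ge0$ be a real number, $g$ a metric and $v$ a positive smooth function. The smooth metric measure space $(M,g,v^mdv_g)$ has the weighted scalar curvature
\[
R^m_{g,v}=R_g-2m\frac{\Delta_g v}{v}-m(m-1)\frac{|\nabla v|_g^2}{v^2}.
\]
Its conformal class consists of the pairs $(f^2g,fv)$ with $f>0$ smooth. The \emph{weighted Yamabe constant} $\Lambda_m$ is the infimum over this class of
\begin{equation}\label{quotient}
\frac{\big(\int_M R^m_{g,v}\,v^m dv_g\big)\big(\int_M v^{m-1}dv_g\big)^{\frac{2m}{n}}}
{\big(\int_M v^m dv_g\big)^{\frac{n+2m-2}{n}}}.
\end{equation}
The class is determined by the metric $g_0=v^{-2}g$, so we write $\Lambda_m=\Lambda_m(M,g_0)$. For $m=0$ this is $Y(M,[g_0])$, and the limit $m\to\infty$ leads to Perelman's $\nu$-entropy \cite{Perelman}. On $\Rn$ one obtains the sharp Gagliardo--Nirenberg inequalities of Del Pino and Dolbeault \cite{DD}.

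\medskip
\noindent{\bf Weighted Yamabe Problem.} {\it Is $\Lambda_m(M,g_0)$ achieved?}
\medskip

Case showed that the answer is yes when $m$ is an integer, and no for the round sphere when $m=\frac12$. He expected that the problem is always solvable for $m\ge1$, but not for $0<m<1$. For non-integer $m$, the later existence results known to us \cite{Munoz,Souza} need restrictions on the dimension and on the geometry. We settle both parts of the question.

\begin{thm}\label{mainthm}
Let $n\ge3$.
\begin{enumerate}
\item[(i)] If $m\ge1$, then $\Lambda_m(M,g_0)$ is achieved for every closed $(M^n,g_0)$. Moreover,
\begin{equation}\label{strict}
\Lambda_m(M,g_0)<\Lambda_m(\Rn),
\end{equation}
except when $m=1$ and $(M,g_0)$ is a round sphere, in which case equality holds.
\item[(ii)] If $0<m<1$, then $\Lambda_m(\Sn,g_{\Sn})=\Lambda_m(\Rn)$, and this infimum is not achieved.
\end{enumerate}
\end{thm}

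By a criterion of Case, \eqref{strict} implies the existence of a minimizer. To prove \eqref{strict} we follow the plan used by Ge, Wang and Wei \cite{GWW} for the quotient of the $Q$ curvature by the scalar curvature, which goes back to Sheng, Trudinger and Wang \cite{STW}. One bounds the new constant in terms of $Y(M,[g_0])$, by an inequality that is exact on the model space. The strict inequality is then inherited from Aubin and Schoen, and no expansion of test functions or new positive mass theorem is needed. Put
\[
\lambda_m=\lambda_m(M,g_0):=\frac{\Lambda_m(M,g_0)}{\Lambda_m(\Rn)}.
\]

\begin{thm}\label{comparison}
Let $m\ge1$ and $\Lambda_m(M,g_0)>0$. Then $\lambda_m\le\lambda_l$ for every $l\in[0,m)$, and the inequality is strict if $m>1$. In particular,
\begin{equation}\label{vsY}
\Lambda_m(M,g_0)\le\frac{\Lambda_m(\Rn)}{Y(\Sn)}\,Y(M,[g_0]).
\end{equation}
\end{thm}

The condition $m\ge 1$ is optimal. For $0<m<1$, inequality \eqref{vsY} fails on every positive Einstein manifold other than the sphere (Corollary \ref{einstein}).

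In \cite{GWW} the comparison metric is obtained from a Yamabe metric by solving a linear equation, and is controlled by the maximum principle and H\"older's inequality. Here we use the whole ordered family of metrics $(u+t)^{-2}g_0$, $t\ge0$. The total weighted scalar curvature with parameter $m-\theta$ is a fractional integral, of order $\theta$ in $t$, of the one with parameter $m$. This turns Theorem \ref{comparison} into a sharp inequality for a single function of $t$, which follows from concavity and H\"older's inequality. The H\"older exponent is $\frac{n+2m-2}{n}$, and this is where $m\ge1$ enters.

Theorem \ref{comparison} also gives lower bounds. We show that $\lambda_1=1$ on the round sphere, and part (ii) of Theorem \ref{mainthm} follows by comparison. At $m=\infty$ the Laplace transform replaces the fractional integral, and we obtain the following by-product.

\begin{thm}\label{submanifold}
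Let $\Sigma$ be an $n$-dimensional submanifold of $\R^{n+k}$ without boundary, with $n\ge3$ and $k$ arbitrary. Let $H$ be the trace of its second fundamental form. For all $w\in C_c^\infty(\Sigma)$,
\[
\int_\Sigma\Big(\frac{4(n-1)}{n-2}|\nabla w|^2+|H|^2w^2\Big)\ge Y(\Sn)\Big(\int_\Sigma|w|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}{n}}.
\]
\end{thm}

For $H=0$ this is the Sobolev inequality with the sharp Euclidean constant. If moreover $k\le2$, it follows by symmetrization from Brendle's isoperimetric inequality \cite{BrendleIso}. The codimension-free constants of Balogh, Krist\'aly and Mester \cite{BKM} are sharp only as $n\to\infty$.

\medskip
\noindent{\it Organization.} Section \ref{sec:review} recalls the two Yamabe problems and states the results we quote. Section \ref{sec:sphere} contains the sharp inequality on $\Sn$ for $m=1$. In Section \ref{sec:constants} we compare the constants $\Lambda_m$. Existence for $m\ge1$ and nonexistence for $0<m<1$ are proved in Sections \ref{sec:existence} and \ref{sec:nonexistence}. Section \ref{sec:entropy} treats $m=\infty$, with the help of an elementary inequality proved in the Appendix.

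\section{The classical and the weighted Yamabe problem}\label{sec:review}

\subsection{The Yamabe problem}
Let $\omega_n$ be the volume of the unit sphere $\Sn$. We use the following classical facts; see \cite{Aubin,Obata,Schoen,LP}.

\begin{thm}\label{classical}
\begin{enumerate}
\item[(i)] $Y(\Sn)=n(n-1)\omega_n^{2/n}$. The nonnegative minimizers in $H^1(\Sn)$ of the Yamabe quotient are the functions $(a+b\cdot\xi)^{-\frac{n-2}{2}}$, where $\xi\in\Sn$, $b\in\R^{n+1}$ and $a>|b|$. The corresponding metrics are round.
\item[(ii)] $Y(M,[g_0])\le Y(\Sn)$, with equality only if $(M,g_0)$ is conformally diffeomorphic to $\Sn$.
\end{enumerate}
\end{thm}

\subsection{The weighted Yamabe problem}
Put $N=n+m$. The members of the conformal class determined by $g_0$ are the pairs $(g,v)=(u^{-2}g_0,u^{-1})$ with $u>0$. From now on, integrals and derivatives refer to $g_0$. We have $v^mdv_g=u^{-N}dv_{g_0}$ and
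\[
R^m_{g,v}=R_{g_0}u^2+2(N-1)u\Delta u-N(N-1)|\nabla u|^2 .
\]
Define
\[
E_m(u)=\int_M\Big(R_{g_0}u^{2-N}+(N-1)(N-2)u^{-N}|\nabla u|^2\Big),\qquad V_p(u)=\int_Mu^{-p}.
\]
After an integration by parts, \eqref{quotient} becomes
\begin{equation}\label{Im}
I_m(u)=\frac{E_m(u)\,V_{N-1}(u)^{\frac{2m}{n}}}{V_N(u)^{\frac{n+2m-2}{n}}},
\qquad \Lambda_m(M,g_0)=\inf_{0<u\in C^\infty(M)}I_m(u).
\end{equation}
The quotient does not change if $u$ or $g_0$ is multiplied by a positive constant. Its critical points satisfy $R^m_{g,v}+c_1v^{-1}=c_2$ with constants $c_1,c_2$.

In terms of $w=u^{-\frac{N-2}{2}}$,
\begin{equation}\label{wform}
E_m=\int_M\Big(\frac{4(N-1)}{N-2}|\nabla w|^2+R_{g_0}w^2\Big),\qquad
V_{N-1}=\int_M|w|^{\frac{2(N-1)}{N-2}},\qquad V_N=\int_M|w|^{\frac{2N}{N-2}}.
\end{equation}
This is the form used in \cite{Case}, where the quotient carries the extra factor $\frac{N-2}{4(N-1)}$. The ratio $\lambda_m$ is not affected by this factor. By density, the infimum over $w\in H^1(M)\setminus\{0\}$ is again $\Lambda_m$. If $w$ is a minimizer in $H^1$, then $|w|$ is smooth and positive, by elliptic regularity and the strong maximum principle. So nothing is lost by working with \eqref{Im}.

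\begin{thm}[Del Pino--Dolbeault \cite{DD}; Aubin and Talenti for $m=0$]\label{DDthm}
For $m\ge0$, the infimum $\Lambda_m(\Rn)$ of $I_m$ on Euclidean space is achieved by $u_*=1+|x|^2$.
\end{thm}

\begin{thm}[Case \cite{Case}]\label{criterion}
For $m\ge0$ and every closed $(M^n,g_0)$, $n\ge 3$, one has $\Lambda_m(M,g_0)\le\Lambda_m(\Rn)$. If the inequality is strict, then $\Lambda_m(M,g_0)$ is achieved by a smooth positive function.
\end{thm}

Case verified the strict inequality for integer $m$ by inserting a minimizer of $I_m$ into $I_{m+1}$. For nonnegative constants this gives $\lambda_{m+1}\le\lambda_m$, and induction from $m=0$ applies. This is the closest predecessor of Theorem \ref{comparison}. For non-integer $m$ such an induction would have to start in $(0,1)$, where minimizers may not exist. Mu\~noz Posso \cite{Munoz} and de Souza \cite{Souza} treated some non-integer $m$ in high dimensions with local test functions of Aubin's type.

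\subsection{The constants of \texorpdfstring{$\Rn$}{Rn}}
For $p>\frac n2$ and $t\ge0$,
\begin{equation}\label{modelV}
V_p(u_*+t)=\pi^{\frac n2}\,\frac{\Gamma(p-\frac n2)}{\Gamma(p)}\,(1+t)^{\frac n2-p}.
\end{equation}
Since $|\nabla u_*|^2=4(u_*-1)$, we find $E_m(u_*)=2n(N-2)V_{N-1}(u_*)$. Hence
\[
\Lambda_m(\Rn)=2\pi n(N-2)\Big(\frac{N-1}{\sigma}\Big)^{\frac{2\sigma}{n}}\Big(\frac{\Gamma(\sigma)}{\Gamma(N-1)}\Big)^{\frac2n},
\qquad \sigma=\frac n2+m-1 .
\]
In particular,
\begin{equation}\label{01}
\Lambda_0(\Rn)=\Lambda_1(\Rn)=4\pi n(n-1)\Big(\frac{\Gamma(\frac n2)}{\Gamma(n)}\Big)^{\frac2n}=Y(\Sn).
\end{equation}
As $u_*(x)+t=(1+t)\,u_*(x/\sqrt{1+t})$, scale invariance also gives
\begin{equation}\label{modelI}
I_m(u_*+t)=\Lambda_m(\Rn)\qquad\text{for all }t\ge0 .
\end{equation}

\section{A Sobolev inequality on the sphere and its extremals}\label{sec:sphere}

Bakry observed that Gagliardo--Nirenberg inequalities follow from a Sobolev inequality on a product with a Euclidean factor; see \cite[Section 6.10]{BGL}. Case's example for $m=\frac12$ comes in this way from $\Sn\times\R$. For $m=1$ the product $\Sn\times\R^2$ is not conformally flat. We use the hyperbolic plane in place of $\R^2$; its curvature cancels in the final formula.

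\begin{thm}\label{sphere}
On the unit sphere $\Sn$, every positive smooth function $u$ satisfies
\begin{equation}\label{sphereineq}
E_1(u)\ge Y(\Sn)\,V_{n+1}(u)\,V_n(u)^{-\frac2n}.
\end{equation}
Equality holds if and only if $u=a+b\cdot\xi$ with $a>|b|$. In particular, $\lambda_1(\Sn,g_\Sn)=1$.
\end{thm}

\begin{proof}
Let $\mathbb H^2$ have curvature $-1$ and polar coordinates $(r,\eta)$, $\eta\in\mathbb S^1$. The map
\[
(\xi,r,\eta)\mapsto\Big(\frac{\xi}{\cosh r},\ \eta\tanh r\Big)
\]
embeds $\Sn\times\mathbb H^2$ in $\mathbb S^{n+2}$ and pulls the round metric back to $(\cosh r)^{-2}(g_\Sn+g_{\mathbb H^2})$. By conformal invariance,
\begin{equation}\label{product}
\int_{\Sn\times\mathbb H^2}\Big(\frac{4(n+1)}{n}|\nabla\varphi|^2+\big(n(n-1)-2\big)\varphi^2\Big)
\ge Y(\mathbb S^{n+2})\Big(\int_{\Sn\times\mathbb H^2}|\varphi|^{\frac{2(n+2)}{n}}\Big)^{\frac{n}{n+2}}
\end{equation}
for compactly supported $\varphi$. Since the product is complete, \eqref{product} holds for all $\varphi\in H^1(\Sn\times\mathbb H^2)$.

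Given $k>0$, put $t=k(\cosh r-1)$ and $\varphi=(u+t)^{-n/2}$. Then $|\nabla t|^2=t^2+2kt$, and the area element of $\mathbb H^2$, integrated in $\eta$, is $\frac{2\pi}{k}\,dt$. We have
\[
\int_0^\infty\frac{t\,dt}{(u+t)^{n+2}}=\frac{u^{-n}}{n(n+1)},\qquad
\int_0^\infty\frac{t^2\,dt}{(u+t)^{n+2}}=\frac{2u^{1-n}}{(n-1)n(n+1)}.
\]
Thus $\varphi\in H^1$, and the left side of \eqref{product} equals
\[
\frac{2\pi}{k}\int_\Sn\Big(nu^{-n-1}|\nabla u|^2+\frac{2u^{1-n}}{n-1}+2ku^{-n}+\frac{n(n-1)-2}{n-1}u^{1-n}\Big)
=\frac{2\pi}{k}\Big(\frac{E_1(u)}{n-1}+2kV_n(u)\Big).
\]
The integral on the right side is $\frac{2\pi}{k(n+1)}V_{n+1}(u)$. Using $\omega_{n+2}=\frac{2\pi}{n+1}\omega_n$, we obtain
\begin{equation}\label{withk}
k^{-\frac{2}{n+2}}\Big(\frac{E_1(u)}{n-1}+2kV_n(u)\Big)\ge(n+2)\,\omega_n^{\frac{2}{n+2}}\,V_{n+1}(u)^{\frac{n}{n+2}}.
\end{equation}
The left side is smallest for $k=\frac{E_1(u)}{n(n-1)V_n(u)}$. For this $k$, inequality \eqref{withk} reads $k\ge\omega_n^{2/n}V_{n+1}V_n^{-1-2/n}$, which is \eqref{sphereineq}.

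Equality in \eqref{sphereineq} means equality in \eqref{withk} for some $k$. This happens exactly when $(\cosh r)^{n/2}\varphi$, which lies in $H^1(\mathbb S^{n+2})$ by approximation, minimizes the Yamabe quotient. By Theorem \ref{classical}, the function $(u+t)/\cosh r$ is then affine on $\mathbb S^{n+2}$. Setting $r=0$ gives $u=a+b\cdot\xi$. Conversely, for such $u$ and $k=a$, the function $(u+t)/\cosh r=a+b\cdot\xi/\cosh r$ is affine. The last assertion follows from \eqref{01}.
\end{proof}

\section{Comparison of the weighted Yamabe constants}\label{sec:constants}

\subsection{An inequality on the half-line}
We write $\Be$ for the Beta function.

\begin{lem}\label{halfline}
Let $\sigma>1$, $\gamma\ge1$, $0<\theta\le1$ and $\delta=\gamma-1+\frac{\gamma}{\sigma}$. Let $F\in C^1[0,\infty)$ satisfy $F>0$, $F'<0$ and $F(t)=O(t^{-\sigma})$ as $t\to\infty$. Put
\[
X_0=\int_0^\infty F\,t^{\theta-1}dt,\qquad X_1=\int_0^\infty(-F')\,t^{\theta-1}dt .
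\]
Then
\begin{equation}\label{halflineineq}
\int_0^\infty(-F')^\gamma F^{-\delta}\,t^{\theta-1}dt\ \ge\ K^\gamma\,X_1^{\gamma-\frac{\gamma\theta}{\sigma}}\,X_0^{-\delta+\frac{\gamma\theta}{\sigma}},
\end{equation}
where $K=\sigma(\sigma-\theta)^{\frac\theta\sigma-1}\Be(\theta,\sigma-\theta)^{\frac1\sigma}$. Equality holds for $F=c(1+bt)^{-\sigma}$ with $b,c>0$. If $\theta<1$ or $\gamma>1$, it holds only for these functions.
\end{lem}

\begin{proof}
Put $\kappa=1-\frac1\sigma\in(0,1)$ and $c=F(0)$. Choose $b>0$ so that the function $a(t)=c(1+bt)^{-\sigma}$ satisfies $\int_0^\infty a\,t^{\theta-1}dt=X_0$, that is,
\begin{equation}\label{choiceb}
c\,b^{-\theta}\,\Be(\theta,\sigma-\theta)=X_0 .
\end{equation}
Let
\[
S=\int_0^\infty(-F')F^{-\frac1\sigma}\,t^{\theta-1}dt=-\frac1\kappa\int_0^\infty(F^\kappa)'\,t^{\theta-1}dt .
\]
The integrals $X_0$, $X_1$ and $S$ are finite, because $\theta\le1<\sigma$.

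\medskip
\noindent{\bf Step 1.} We claim that
\begin{equation}\label{step1}
S\ge c^{-\frac1\sigma}\,(X_1+\theta bX_0).
\end{equation}
If $\theta=1$, then $S=c^\kappa/\kappa$, $X_1=c$ and $bX_0=c/(\sigma-1)$, so \eqref{step1} is an identity.

Let $\theta<1$. By the strict concavity of $x\mapsto x^\kappa$,
\[
G:=(1-\kappa)a^\kappa+\kappa a^{\kappa-1}F-F^\kappa\ge0,
\]
with equality exactly where $F=a$. The function $G$ is bounded and $C^1$, and $G(0)=0$. Therefore
\begin{equation}\label{G}
\int_0^\infty G'\,t^{\theta-1}dt=(1-\theta)\int_0^\infty G\,t^{\theta-2}dt\ge0 .
\end{equation}
Now $a^{\kappa-1}=c^{-1/\sigma}(1+bt)$ and $(1-\kappa)(a^\kappa)'=-\kappa c^{-1/\sigma}\,b\,a$. Hence
\[
G'=\kappa c^{-\frac1\sigma}\big(b(F-a)+F'+btF'\big)-(F^\kappa)'.
\]
We integrate against $t^{\theta-1}dt$. The term $F-a$ contributes nothing, by the choice of $b$, and $\int_0^\infty F't^\theta dt=-\theta X_0$. So the left side of \eqref{G} equals $\kappa S-\kappa c^{-1/\sigma}(X_1+\theta bX_0)$. This proves \eqref{step1}. For $\theta<1$, equality holds if and only if $F\equiv a$.

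\medskip
\noindent{\bf Step 2.} By the weighted arithmetic-geometric mean inequality,
\[
X_1+\theta bX_0=\sigma\Big[\Big(1-\frac\theta\sigma\Big)\frac{X_1}{\sigma-\theta}+\frac\theta\sigma\,bX_0\Big]
\ge\sigma\Big(\frac{X_1}{\sigma-\theta}\Big)^{1-\frac\theta\sigma}(bX_0)^{\frac\theta\sigma}.
\]
By \eqref{choiceb}, $c^{-1/\sigma}b^{\theta/\sigma}=(\Be(\theta,\sigma-\theta)/X_0)^{1/\sigma}$. Thus \eqref{step1} gives
\begin{equation}\label{step2}
S\ge K\,X_1^{1-\frac\theta\sigma}X_0^{\frac{\theta-1}{\sigma}}.
\end{equation}
If $F=a$, then $X_1=c\sigma b^{1-\theta}\Be(\theta,\sigma+1-\theta)=(\sigma-\theta)bX_0$, and equality holds in \eqref{step2}.

\medskip
\noindent{\bf Step 3.} By the definition of $\delta$, we have $(-F')F^{-1/\sigma}=\big[(-F')^\gamma F^{-\delta}\big]^{1/\gamma}F^{1-1/\gamma}$. Since $\gamma\ge1$, H\"older's inequality yields
\begin{equation}\label{step3}
\int_0^\infty(-F')^\gamma F^{-\delta}\,t^{\theta-1}dt\ge S^\gamma X_0^{1-\gamma}.
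\end{equation}
Together with \eqref{step2}, this is \eqref{halflineineq}. For $\gamma=1$, \eqref{step3} is an identity. For $\gamma>1$, equality holds in \eqref{step3} if and only if $-F'$ is a constant multiple of $F^{1+1/\sigma}$, which means that $F^{-1/\sigma}$ is affine. The statements on equality follow.
\end{proof}

\subsection{\texorpdfstring{$\Lambda_m$ vs $\Lambda_l$}{Comparing two parameters}}

\begin{prop}\label{step}
Let $m\ge1$, $0<\theta\le1$ and $l=m-\theta$. Assume $\Lambda_m(M,g_0)>0$. Then every positive smooth function $u$ on $M$ satisfies
\begin{equation}\label{stepineq}
I_l(u)\ge\lambda_m\,\Lambda_l(\Rn).
\end{equation}
The inequality is strict unless $m=1$ and $l=0$.
\end{prop}

\begin{proof}
Put $N=n+m$ and $L=n+l=N-\theta$, so that $L\ge3$. We start from the formula
\begin{equation}\label{beta}
\int_0^\infty(x+t)^{-p}\,t^{\theta-1}dt=\Be(\theta,p-\theta)\,x^{\theta-p},\qquad x>0,\quad p>\theta .
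\end{equation}
Observe that
\[
(N-1)(N-2)\,\Be(\theta,L)=\frac{\Gamma(\theta)\Gamma(L)}{\Gamma(N-2)}=(L-1)(L-2)\,\Be(\theta,L-2).
\]
So \eqref{beta}, with $p=N-2$ and $p=N$, and Fubini's theorem give the identity
\begin{equation}\label{fractional}
\int_0^\infty E_m(u+t)\,t^{\theta-1}dt=\Be(\theta,L-2)\,E_l(u).
\end{equation}

Let
\[
\sigma=\frac n2+m-1,\qquad\gamma=\frac{2\sigma}{n}=\frac{n+2m-2}{n},\qquad\delta=\frac{2m}{n},\qquad F(t)=V_{N-1}(u+t).
\]
As $m\ge1$, we have $\sigma>1$ and $\gamma\ge1$. Also $\delta=\gamma-1+\gamma/\sigma$. The function $F$ satisfies $-F'(t)=(N-1)V_N(u+t)>0$, and
\begin{equation}\label{decay}
F(t)\le\Vol(g_0)\,t^{1-N}=\Vol(g_0)\,t^{-\sigma-\frac n2}.
\end{equation}
Thus Lemma \ref{halfline} applies to $F$. By \eqref{beta},
\[
X_0=\Be(\theta,L-1)\,V_{L-1}(u),\qquad X_1=(N-1)\,\Be(\theta,L)\,V_L(u).
\]
The definition of $\Lambda_m=\Lambda_m(M,g_0)$, applied to $u+t$, gives
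\begin{equation}\label{eacht}
E_m(u+t)\ge\Lambda_m\,(N-1)^{-\gamma}\,(-F'(t))^\gamma F(t)^{-\delta}\qquad\text{for all }t\ge0 .
\end{equation}
We insert \eqref{eacht} into \eqref{fractional} and use \eqref{halflineineq}. Since $\gamma-\frac{\gamma\theta}{\sigma}=\frac{n+2l-2}{n}$ and $\delta-\frac{\gamma\theta}{\sigma}=\frac{2l}{n}$, the result is
\begin{equation}\label{withC}
E_l(u)\ge C\,\Lambda_m\,V_L(u)^{\frac{n+2l-2}{n}}\,V_{L-1}(u)^{-\frac{2l}{n}},
\qquad\text{that is,}\qquad I_l(u)\ge C\,\Lambda_m,
\end{equation}
where $C>0$ depends only on $n$, $m$ and $\theta$.

To identify $C$, we run the same computation on $\Rn$ with $u=u_*$. Identity \eqref{fractional} remains valid, since all integrands are nonnegative. By \eqref{modelI}, equality holds in \eqref{eacht} for every $t$. By \eqref{modelV}, $F$ is a multiple of $(1+t)^{-\sigma}$, so equality holds in \eqref{halflineineq}. Therefore $\Lambda_l(\Rn)=C\Lambda_m(\Rn)$, and \eqref{withC} is \eqref{stepineq}.

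On a closed manifold, \eqref{decay} shows that $F$ is not of the form $c(1+bt)^{-\sigma}$. Hence \eqref{halflineineq} is strict unless $\theta=\gamma=1$, that is, unless $m=1$ and $l=0$.
\end{proof}

\begin{cor}\label{monotone}
Let $m\ge1$, $0\le l<m$ and $\lambda_m>0$. Then $\lambda_m\le\lambda_l$. The inequality is strict if $\Lambda_l(M,g_0)$ is achieved and $l>0$.
\end{cor}

\begin{proof}
Choose $m=m_0>m_1>\dots>m_j=l$ with $m_{i-1}-m_i\le1$ for all $i$ and $m_{j-1}\ge1$. If $l<1$, we can take $m_{j-1}=1$. Taking the infimum over $u$ in \eqref{stepineq}, we get successively $0<\lambda_{m_0}\le\lambda_{m_1}\le\dots\le\lambda_{m_j}$. If $\Lambda_l$ is achieved and $l>0$, we apply the strict form of \eqref{stepineq} to a minimizer in the last step.
\end{proof}

\section{Existence for \texorpdfstring{$m\ge1$}{m at least 1}}\label{sec:existence}

We begin with $m=1$. Existence for this value is contained in \cite{Case}. We include the short argument, because the case $m>1$ rests on it.

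\begin{lem}\label{mone}
We have $\lambda_1\le1$, with equality if and only if $(M,g_0)$ is a round sphere. In all cases $\Lambda_1(M,g_0)$ is achieved.
\end{lem}

\begin{proof}
On a round sphere, Theorem \ref{sphere} shows that $\lambda_1=1$ and that constants are minimizers.

Conversely, assume $\lambda_1\ge1$. Corollary \ref{monotone} gives $\lambda_0\ge\lambda_1\ge1$. By Theorem \ref{classical} and \eqref{01}, $\lambda_0=\lambda_1=1$, and there is $u>0$ such that $(M,u^{-2}g_0)$ is a round sphere. Consider
\[
D(t)=E_0(u+t)-Y(\Sn)\,V_n(u+t)^{\frac{n-2}{n}},\qquad t\ge0 .
\]
Then $D\ge0$ and $D(0)=0$. Since $\lambda_1=1$,
\[
D'(t)=-(n-2)\Big(E_1(u+t)-Y(\Sn)\,V_{n+1}(u+t)\,V_n(u+t)^{-\frac2n}\Big)\le0 .
\]
Hence $D\equiv0$, that is, $I_0(1+u/t)=Y(\Sn)$ for all $t>0$. Letting $t\to\infty$, we see that $g_0$ itself minimizes the Yamabe quotient. By Theorem \ref{classical}, $g_0$ is round.

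In all other cases $\lambda_1<1$, and Theorem \ref{criterion} provides a minimizer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} (i)]
By Lemma \ref{mone} we may assume $m>1$. If $\lambda_m\le0$, then \eqref{strict} is obvious. If $\lambda_m>0$, we apply Corollary \ref{monotone} with $l=1$. Since $\Lambda_1(M,g_0)$ is achieved, we obtain $\lambda_m<\lambda_1\le1$. This proves \eqref{strict}, and Theorem \ref{criterion} gives a smooth positive minimizer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
The inequality is Corollary \ref{monotone}, and \eqref{vsY} is the case $l=0$. Let $m>1$ and $l'=\max\{l,1\}$. By Theorem \ref{mainthm} (i), $\Lambda_{l'}(M,g_0)$ is achieved. Hence $\lambda_m<\lambda_{l'}\le\lambda_l$.
\end{proof}

\section{Nonexistence for \texorpdfstring{$0<m<1$}{m between 0 and 1}}\label{sec:nonexistence}

\begin{proof}[Proof of Theorem \ref{mainthm} (ii)]
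On the round sphere $\lambda_1=1$, by Theorem \ref{sphere}. We apply Proposition \ref{step} with upper parameter $1$ and $\theta=1-m\in(0,1)$. It gives
\[
I_m(u)>\Lambda_m(\Rn)\qquad\text{for every positive }u\in C^\infty(\Sn).
\]
On the other hand, $\Lambda_m(\Sn,g_\Sn)\le\Lambda_m(\Rn)$ by Theorem \ref{criterion}. So the two constants agree, and no function achieves the infimum.
\end{proof}

The same argument shows that Theorem \ref{comparison} is sharp on closed manifolds.

\begin{cor}\label{einstein}
Let $(M,g_0)$ be an Einstein manifold of positive scalar curvature which is not a round sphere. Then
\[
\lambda_0=\lambda_1<\lambda_m\qquad\text{for all }0<m<1 .
\]
Thus \eqref{vsY} is an equality for $m=1$ and is false for $0<m<1$.
\end{cor}

\begin{proof}
Normalize $Ric_{g_0}=(n-1)g_0$ and put $\beta=\Vol(g_0)/\omega_n$. We use the symmetrization based on the L\'evy--Gromov inequality; see \cite{Ilias}. It assigns to each $w\ge0$ in $H^1(M)$ a function $w^*\in H^1(\Sn)$ with
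\[
\int_Mw^p=\beta\int_\Sn(w^*)^p\quad\text{for all }p>0,\qquad \int_M|\nabla w|^2\ge\beta\int_\Sn|\nabla w^*|^2 .
\]
By \eqref{wform} and Theorem \ref{sphere},
\[
\Lambda_1(M,g_0)\ge\beta^{\frac2n}\,Y(\Sn)=I_0(1)\ge Y(M,[g_0]).
\]
With \eqref{01} and Corollary \ref{monotone}, this gives $\lambda_1=\lambda_0>0$. By Lemma \ref{mone}, $\lambda_1<1$.

Let $0<m<1$. If $\lambda_m=1$, we are done. Otherwise $\Lambda_m(M,g_0)$ is achieved, and Corollary \ref{monotone} gives $\lambda_1<\lambda_m$.
\end{proof}

\begin{remark}
For $0<m<1$ we do not classify the spaces on which a minimizer exists. Theorem \ref{mainthm} (ii) concerns minimizers only: on the sphere, constants are critical points of $I_m$ for every $m$.
\end{remark}

\section{The endpoint \texorpdfstring{$m=\infty$}{m = infinity}}\label{sec:entropy}

\subsection{\texorpdfstring{$\nu$ vs $Y$}{Entropy vs Yamabe constant}}
It is classical that a logarithmic Sobolev inequality at all scales implies a Sobolev inequality with some constant; see \cite{BCLS,BGL}. The method of Section \ref{sec:constants} gives this implication with the best constant. In this section the manifold need not be compact or complete.

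\begin{thm}\label{entropy}
Let $(M^n,g)$ be a Riemannian manifold without boundary, $n\ge3$, let $P$ be a continuous function on $M$, and let $\nu\in\R$. Assume that
\begin{equation}\label{logsob}
\tau\int_M\big(4|\nabla f|^2+Pf^2\big)-\int_Mf^2\log f^2-\frac n2\log(4\pi\tau)-n\ge\nu
\end{equation}
for all $\tau>0$ and all $f\in C_c^\infty(M)$ with $\int_Mf^2=1$. Then, for all $w\in C_c^\infty(M)$,
\begin{equation}\label{sob}
\int_M\Big(\frac{4(n-1)}{n-2}|\nabla w|^2+Pw^2\Big)\ge e^{\frac{2\nu}{n}}\,Y(\Sn)\Big(\int_M|w|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}{n}}.
\end{equation}
\end{thm}

For closed $M$ and $P=R_g$ this reads $Y(M,[g])\ge e^{2\nu(g)/n}\,Y(\Sn)$, where $\nu(g)$ is Perelman's entropy. That is the formal limit of Case's inequalities $\lambda_{m+1}\le\lambda_m$.

\begin{proof}
Letting $\tau\to\infty$ in \eqref{logsob} shows that $q(f):=\int_M(4|\nabla f|^2+Pf^2)$ is positive. The choice $\tau=n/(2q(f))$ gives
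\begin{equation}\label{optimized}
q(f)\ge2\pi n\,\exp\Big(1+\frac{2\nu}{n}+\frac2n\int_Mf^2\log f^2\Big)\qquad\text{if }\int_Mf^2=1 .
\end{equation}

Put $\kappa=\frac{n-2}{n}$, and normalize $w\not\equiv0$ by $\int_M|w|^{\frac{2n}{n-2}}=\Gamma(\frac n2)/\Gamma(n)$. On $\Omega=\{w\ne0\}$ let $u=|w|^{-\frac{2}{n-2}}$. For $s>0$, the function $f_s=e^{-su/2}$, extended by zero, belongs to $C_c^\infty(M)$. Put
\[
Z(s)=\int_\Omega e^{-su},\qquad h(s)=s^{\frac n2}Z(s).
\]
Then $0<Z(s)\le\Vol(\Omega)\,e^{-s\inf u}$ with $\inf u>0$, and
\[
\int_0^\infty s^{\frac n2-1}h\,ds=\Gamma(n)\int_\Omega u^{-n}=\Gamma\Big(\frac n2\Big).
\]
For $f=Z^{-1/2}f_s$ we have $\int_Mf^2\log f^2=sZ'/Z-\log Z$. So \eqref{optimized} becomes
\[
s^{n-3}\int_\Omega\big(s^2|\nabla u|^2+P\big)e^{-su}\ \ge\ 2\pi n\,e^{\frac{2\nu}{n}}\,s^{\frac n2-2}\,h^\kappa\exp\Big(\frac{2sh'}{nh}\Big).
\]
We integrate over $s\in(0,\infty)$. The left side gives
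\[
\Gamma(n-2)\int_\Omega\Big((n-1)(n-2)u^{-n}|\nabla u|^2+Pu^{2-n}\Big),
\]
which is $\Gamma(n-2)$ times the left side of \eqref{sob}. By Lemma \ref{transport} in the Appendix, the right side gives at least $\frac{4\pi n}{n-2}\,e^{2\nu/n}\,\Gamma(\frac n2)$. Hence the left side of \eqref{sob} is at least
\[
4\pi n(n-1)\,e^{\frac{2\nu}{n}}\,\frac{\Gamma(\frac n2)}{\Gamma(n)}.
\]
By \eqref{01} and the normalization of $w$, this is the right side of \eqref{sob}.
\end{proof}

\subsection{Submanifolds of Euclidean space}
We quote the following inequality, which holds in every codimension.

\begin{thm}[Brendle \cite{BrendleLog}]\label{brendle}
Let $\Sigma$ be a closed $n$-dimensional submanifold of a Euclidean space, and let $\rho$ be a positive smooth function on $\Sigma$. Then
\[
\int_\Sigma\rho\Big(\log\rho+n+\frac n2\log(4\pi)\Big)-\int_\Sigma\frac{|\nabla\rho|^2}{\rho}-\int_\Sigma\rho\,|H|^2\le\Big(\int_\Sigma\rho\Big)\log\Big(\int_\Sigma\rho\Big).
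\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{submanifold}]
By Theorem \ref{entropy}, it is enough to verify \eqref{logsob} on $\Sigma$ with $P=|H|^2$ and $\nu=0$. After rescaling $\Sigma$ we may take $\tau=1$.

Let $f\in C_c^\infty(\Sigma)$ with $\int_\Sigma f^2=1$. Choose a compact smooth domain $\Omega\subset\Sigma$ whose interior contains the support of $f$. Choose a smooth function $\phi$ on $\Omega$ which equals $1$ near this support, is positive in the interior, and vanishes with nonzero differential on $\partial\Omega$. Then
\[
\Sigma'=\{(x,y)\in\Omega\times\R:\ y^2=\phi(x)\}
\]
is a closed submanifold of $\R^{n+k+1}$. At height $y=1$ it contains a translate of a neighborhood of the support of $f$. We transplant $f$ there, extend it by zero, and apply Theorem \ref{brendle} on $\Sigma'$ to $\rho=f^2+\varepsilon$. Since $|\nabla\rho|^2/\rho\le4|\nabla f|^2$, letting $\varepsilon\to0$ gives \eqref{logsob}.
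\end{proof}

\appendix
\section{An inequality of Bliss type}

The following lemma is a limiting form of Bliss's inequality \cite{Bliss}. We prove it by monotone transport, in the manner of \cite{CNV}.

\begin{lem}\label{transport}
Let $n\ge3$ and $\kappa=\frac{n-2}{n}$. Let $h\in C^1(0,\infty)$ be positive, with $\int_0^\infty s^{\frac n2-1}h\,ds=\Gamma(\frac n2)$. Assume that $s^{\frac n2}h(s)\to0$ as $s\to0$ and as $s\to\infty$. Then
\[
\int_0^\infty s^{\frac n2-2}\,h^\kappa\exp\Big(\frac{2sh'}{nh}\Big)ds\ge\frac{2}{n-2}\,\Gamma\Big(\frac n2\Big).
\]
\end{lem}

\begin{proof}
Define an increasing function $T:(0,\infty)\to(0,\infty)$ by
\[
\int_0^{T(s)}r^{\frac n2-1}e^{-r}dr=\int_0^sr^{\frac n2-1}h(r)\,dr .
\]
Then $(T/s)^{\frac n2-1}T'=he^T$. By the arithmetic-geometric mean inequality,
\begin{equation}\label{amgm}
\kappa\,\frac Ts+\frac2n\,T'\ge\Big(\frac Ts\Big)^\kappa(T')^{\frac2n}=(he^T)^{\frac2n}.
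\end{equation}
We use $e^x\ge e^{-y}(1+x+y)$ with $x=\frac{2sh'}{nh}$ and $y=\frac{2T}{n}$. With $\Phi=s^{\frac n2-1}h^\kappa e^{-\frac{2T}{n}}$, this gives
\[
s^{\frac n2-2}\,h^\kappa\exp\Big(\frac{2sh'}{nh}\Big)
\ge\frac{2}{n-2}\Big[\Phi'+\Phi\Big(\kappa\,\frac Ts+\frac2n\,T'\Big)\Big]
\ge\frac{2}{n-2}\big[\Phi'+s^{\frac n2-1}h\big],
\]
where the last step is \eqref{amgm}. Since $0\le\Phi\le(s^{n/2}h)^\kappa$, the function $\Phi$ tends to zero at both ends. Integration completes the proof.
\end{proof}

\end{document}
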